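\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\V}{\mathbb V}
\newcommand{\e}{\mathsf e}
\newcommand{\w}{\mathsf w}
\newcommand{\un}{\underline}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title{Stability of entropy boundary layers in the vanishing dissipation limit}
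\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the compressible Navier--Stokes--Fourier system in two and three space dimensions, with small viscosity and heat conductivity, a prescribed wall temperature, and the no-slip or the slip condition. We prove that entropy boundary layers of arbitrary amplitude are nonlinearly stable in Sobolev spaces, as long as the underlying Euler flow is smooth and its pressure gradient vanishes on the wall. For the no-slip condition without body force, this only asks that the Euler velocity vanish on the wall. The condition on the pressure is sharp: when it fails, a suitable wall temperature either forces a velocity layer or makes the entropy layer nonlinearly unstable. The proof rests on a reduction of the linearized system by a Lagrangian displacement and a tangential corrector.
\end{abstract}

\maketitle

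\section{Introduction}

Let $d=2$ or $3$. Let $\Omega$ be a smooth bounded domain of $\R^d$, or the slab $\mathbb T^{d-1}\times(0,1)$, and let $\Gamma$ be its boundary. We write $\Omega=\{\varphi>0\}$, where $\varphi$ is smooth and equals the distance to $\Gamma$ in a collar of $\Gamma$. We put $n=\nabla\varphi$, the inward normal. With $\X_u=\partial_t+u\cdot\nabla$, the \textbf{Navier--Stokes--Fourier system} is
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\X_u\rho+\rho\dv u=0,\\
&\rho(\X_uu-f)+\nabla p=\eps^2\dv\bS(u),\\
&\rho\theta\,\X_us=\eps^2\dv(\kappa\nabla\theta)+\eps^2\,\bS(u):\nabla u .
\end{aligned}\right.
\end{equation}
Here $f(t,x)$ is a smooth force, $\bS(u)=2\mu\,\bD u+\mu_1(\dv u)I$, and $\bD u$ is the symmetric gradient. The coefficients are smooth functions of $\theta$ with $\mu>0$, $2\mu+d\mu_1\ge0$ and $\kappa>0$. The density and the temperature are smooth positive functions of the pressure and the entropy $(p,s)\in(0,\infty)\times\R$. We assume that
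\[
\rho_p>0,\qquad \theta_s>0,\qquad \theta_p=-\rho_s/\rho^2,\qquad \theta(p,\R)=(0,\infty).
\]
Polytropic gases are included. On $\Gamma$ we prescribe a smooth temperature $\theta=\theta_w(t,x)>0$, together with one of the conditions
\[
\text{(D)}\quad u=0,\qquad\qquad \text{(N)}\quad u\cdot n=0,\quad (\bD u\,n)_{\rm tan}=0 .
\]
For $\eps=0$ we obtain the Euler system, whose solutions do not take the value $\theta_w$ on $\Gamma$. One therefore expects an \textbf{entropy boundary layer} of width $\eps$ and of amplitude one.

In one space dimension this limit was analyzed by F.~Rousset \cite{Ro}. As a first step toward several dimensions, F.~Sueur \cite{Su} constructed stable entropy layers for the Euler system itself, adapting the work of C.~Cheverry, O.~Gu\`es and G.~M\'etivier \cite{CGM} on entropy waves. He assumed that $f=0$ and that the Euler flow away from the layer satisfies
\begin{equation}\label{sueur}
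\X_{u^0}u^0=0\quad\text{and}\quad \X_{u^0}p^0=0\qquad\text{on }\Gamma .
\end{equation}
The viscous problem which motivates \cite{Su} is not treated there.

The multidimensional viscous results known to us concern other situations. Noncharacteristic layers are studied in \cite{GMWZ}. With slip conditions, convergence is proved in \cite{WW,Wa} for solutions without a layer of amplitude one, and in \cite{Fe} for insulated walls. The papers \cite{XY,DJ} treat the system linearized about a state without a layer, and \cite{LWY} treats the equations of the thermal layer. For barotropic flows, the Prandtl expansion is justified for analytic data in \cite{WWZ}. In Sobolev spaces, large velocity layers are known to suffer from instabilities \cite{Gr,YZ}.

Our goal is to decide when a \textbf{large entropy layer of \eqref{NSF} is stable in several space dimensions}, without analyticity and without smallness. The answer is the first condition in \eqref{sueur}. The second one turns out to play no role.

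\section{Overview of the results}

A \emph{ground state} is a smooth solution $(p^0,u^0,s^0)$ of the Euler system on $[0,T]\times\overline\Omega$, with $u^0\cdot n=0$ on $\Gamma$, and with $u^0=0$ on $\Gamma$ in case (D). We will use two conditions:
\[
\text{(T)}\quad \nabla_\Gamma p^0=0\ \text{ on }[0,T]\times\Gamma,\qquad\qquad
\text{(C)}\quad \nabla p^0=0\ \text{ on }[0,T]\times\Gamma .
\]
Condition (C) says that $\X_{u^0}u^0=f$ on $\Gamma$. \emph{In case \textup{(D)} with $f=0$, every ground state satisfies it.}

Let $\cP=C^\infty([0,T]\times\Gamma;\mathcal S(\R_+))$, where $\mathcal S$ is the Schwartz space. We regard $\tilde V(t,y,z)\in\cP$ as the function $\chi_0(x)\tilde V(t,y(x),\varphi(x)/\eps)$ on $[0,T]\times\Omega$. Here $y(x)$ is the projection on $\Gamma$, and $\chi_0$ is a cutoff supported in the collar and equal to $1$ near $\Gamma$.

A \emph{layer profile} is a pair of smooth functions $S,\w$ of $(t,y,z)$ with $S-s^0|_\Gamma\in\cP$ and
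\begin{equation}\label{prof}
\left\{\begin{aligned}
&\Y R+R(\dv_\Gamma u^0+\partial_z\w)=0,\qquad R\Theta\,\Y S=\partial_z(\kappa(\Theta)\partial_z\Theta),\\
&\w=0\ \text{ and }\ \Theta=\theta_w\quad\text{for }z=0 .
\end{aligned}\right.
\end{equation}
Here $R=\rho(p^0,S)$, $\Theta=\theta(p^0,S)$, $\Y=\partial_t+u^0\cdot\nabla_\Gamma+\w\partial_z$, and the ground state is evaluated on $\Gamma$. We put $\tilde\theta^0=\Theta-\theta^0|_\Gamma$. Layer profiles exist on the whole interval $[0,T]$ for every $\theta_w$ (Lemma \ref{leading}).

By a \emph{strong solution} we mean a solution $U=(\rho,u,\theta)$ with values in a compact set of states, such that $U\in L^\infty H^2$, $(u,\theta)\in L^2H^3$ and $\partial_tU\in L^2H^1$.

\begin{theo}\label{main}
Let a ground state satisfying \textup{(C)}, a wall temperature and a layer profile be given. For small $\eps$, the system \eqref{NSF} has strong solutions on $[0,T]$ such that
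\[
\big\|(p^\eps,u^\eps,\theta^\eps)-(p^0,u^0,\theta^0+\tilde\theta^0)\big\|_{L^\infty((0,T)\times\Omega)}\le C\eps .
\]
Suppose moreover that $f=0$, that the initial ground state is a constant state at rest near $\Gamma$, that $\theta_w$ equals its temperature for small $t$, and that $S|_{t=0}=s^0|_{t=0}$. Then one can take the solutions which have the same initial data as the ground state.
\end{theo}

Theorem \ref{main} follows from more precise statements on \textbf{WKB solutions}. By this we mean families of smooth functions $V^a=(p^a,u^a,\theta^a)$ which satisfy the boundary conditions, solve \eqref{NSF} up to an error $O(\eps^\infty)$ in every $C^m$, and have an asymptotic expansion
\begin{equation}\label{WKB}
V^a\sim\sum_{j\ge0}\eps^j\big(\un V^j(t,x)+\tilde V^j\big),\qquad \tilde V^j\in\cP,\qquad \un V^0=(p^0,u^0,\theta^0),\qquad \tilde p^0=\tilde u^0=0 .
\end{equation}
We write $U^a=(\rho^a,u^a,\theta^a)$.

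\begin{theo}\label{formal}
Under \textup{(T)}, every layer profile is the leading term of a WKB solution.
\end{theo}

We call a WKB solution \emph{stable} if there is an integer $k$ with the following property. Let $N\ge2k$, let $\eps\le\eps_N$, and let $t_0\in[0,T)$. Then every datum $U_{\rm in}$ which satisfies the boundary conditions at time $t_0$ and $\|U_{\rm in}-U^a(t_0)\|_{H^2}\le\eps^N$ generates a unique strong solution on $[t_0,T]$, and
\[
\sup_{[t_0,T]}\|U-U^a\|_{H^2}\le\eps^{N-k}.
\]

\begin{theo}\label{stab}
Under \textup{(C)}, every WKB solution is stable, and $k$ is an absolute constant.
\end{theo}

To describe what happens without (C), we put
\[
g=-\chi_0\,\frac{n\cdot\nabla p^0}{\rho^0},\qquad
\Lambda(t)^2=\sup_{y\in\Gamma,\ z\ge0}\ g\,\frac{\partial_zR}{R}\ \ge0 .
\]
Thus $\Lambda(t)>0$ means that somewhere in the layer heavy gas lies above light gas.

\begin{theo}\label{instab}
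There is an absolute constant $K$ with the following property. Assume \textup{(T)}, and consider a WKB solution with $\Lambda(t_*)>0$ for some $t_*<T$. For all $N,m$ and all small $\eps$, there is a strong solution $U$ of \eqref{NSF} on an interval $[t_*,t_\eps]$, with $t_\eps-t_*\le C\sqrt\eps\,|\log\eps|$, such that $(U-U^a)(t_*)\in C_c^\infty(\Omega)$ and
\[
\|(U-U^a)(t_*)\|_{H^m}\le\eps^N,\qquad \|(u-u^a)(t_\eps)\|_{L^2}\ge\eps^K .
\]
\end{theo}

\begin{coro}\label{iff}
Assume that $\rho_s$ does not vanish. A ground state carries a stable WKB solution for every wall temperature if and only if it satisfies \textup{(C)}.
\end{coro}

Let us explain the \textbf{main difficulty}. A velocity perturbation $v$ displaces the layer, and so creates a temperature perturbation $\vartheta$ of size $v/\eps$. Without heat conduction this does not act on the pressure. With conduction, the pressure equation contains the term $\eps^2\Delta\vartheta$, which is of size $v/\eps$ too. A similar term occurs in the low Mach number limit with large temperature variations. T.~Alazard \cite{Al} absorbs it by subtracting the heat flux from the velocity, and this method has been adapted to domains in \cite{Sun,GJJO}. At a wall with prescribed temperature, however, the modified velocity is no longer tangent to the wall.

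\emph{In section \ref{red}} we get around this in two steps. We first use the Lagrangian displacement, a classical tool \cite{FR} related to the good unknown of S.~Alinhac \cite{Ali}. The key observation is that the only singular term which remains is a \textbf{tangential divergence}. We then absorb this term by an isobaric corrector whose velocity vanishes on the wall. Sections \ref{not}, \ref{ground} and \ref{wkb} contain the notations, examples of ground states and the WKB construction.

\emph{In section \ref{st}} we deduce a uniform $L^2$ estimate. We complete it by higher order estimates in the spirit of A.~Matsumura and T.~Nishida \cite{MN}, and we prove Theorem \ref{stab}. \emph{In section \ref{ins}} we prove Theorem \ref{instab}, using short waves as in \cite{LH} and a comparison of growth rates as in \cite{Gr}.

Three questions are left open. We do not treat Prandtl layers, that is, Euler flows which slip along a wall of type (D). We do not decide the case where $g\not\equiv0$ on $\Gamma$ and $\Lambda\equiv0$. Finally, we follow the instability only up to the size $\eps^K$, which is what the negation of stability requires.

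\section{Setting of the notations}\label{not}

\subsection{The system}
The map $(p,s)\mapsto(\rho,\theta)$ is a diffeomorphism onto an open set. The symbols $p_\rho,p_\theta,s_\theta$ refer to the variables $(\rho,\theta)$. We have $p_\rho>0$ and $c_v:=\theta s_\theta>0$. We put
\[
\beta=\frac{p_\theta}{\rho p_\rho},\qquad c_p=c_v+\frac{\beta\theta p_\theta}{\rho}>0,\qquad \mathsf K(\theta)=\int_1^\theta\kappa .
\]
The last equation of \eqref{NSF} can be replaced by
\begin{equation}\label{temp}
\rho c_v\X_u\theta+\theta p_\theta\dv u=\eps^2\Delta\mathsf K(\theta)+\eps^2\,\bS(u):\nabla u .
\end{equation}
We write $\cN(U)=0$ for the system solved for $\partial_tU$, and we denote by $L$ the linearization of $\cN$ at $U^a$.

Let $\V=H^1_0$ in case (D), and $\V=\{v\in H^1: v\cdot n=0\text{ on }\Gamma\}$ in case (N). For $v\in\V$ we have $\int\partial_iv_j\partial_jv_i=\int(\dv v)^2+O(\|v\|^2_{L^2(\Gamma)})$. Hence, uniformly for $\theta$ in a compact set,
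\begin{equation}\label{korn}
\int_\Omega\bS(v):\nabla v\ge c\|\nabla v\|_{L^2}^2-C\|v\|_{L^2}^2 .
\end{equation}

\subsection{Coefficients}
The fields
\[
Z_j=|n|^2\partial_j-n_j\,n\cdot\nabla,\qquad Z_{d+j}=\varphi\,\partial_j\qquad(1\le j\le d)
\]
generate the smooth vector fields tangent to $\Gamma$. Let $\A$ be the algebra of $\eps$-dependent smooth functions which remain uniformly bounded under any product of the fields $\partial_t$, $Z_j$, $\eps\partial_i$. Let $\B$ be the ideal of those $a\in\A$ which are supported in the collar and satisfy $(\varphi/\eps)^ka\in\A$ for all $k$. We denote by $\A\{h_1,h_2,\dots\}$ a linear combination of the components of $h_1,h_2,\dots$ with coefficients in $\A$, and similarly for $\B$.

From section \ref{red} on, the letters $\rho,u,\theta,p,s$ and all coefficients refer to the WKB solution, and $D=\partial_t+u\cdot\nabla$. By \eqref{WKB}, the functions $u-u^0$, $p-p^0$ and $\theta-\theta^0-\tilde\theta^0$ belong to $\eps\A$. Therefore $\nabla u,\nabla p\in\A$ and $D\A\subset\A$. Since $u^0$ is tangent to $\Gamma$, there are smooth functions $c_{jk}$ such that
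\begin{equation}\label{comm}
[D,Z_j]=\sum_kc_{jk}Z_k+\A\{\eps\nabla\},\qquad [D,\eps\nabla]=\A\{\eps\nabla\},\qquad [Z_j,\eps\nabla]=\A\{\eps\nabla\}.
\end{equation}
The singular parts of the gradients are normal. With $b=\chi_0\,\partial_z\Theta\in\B$, we have
\begin{equation}\label{normal}
\nabla\theta\in\eps^{-1}b\,n+\A,\qquad \eps\nabla\mathsf K(\theta)\in\B\,n+\eps\A,\qquad \eps^2\nabla^2\mathsf K(\theta)\in\B\,n\otimes n+\eps\A .
\end{equation}

\subsection{Norms}
Let $I=[t_0,t_1]\subset[0,T]$, let $\lambda\ge1$, and put $\e(t)=e^{\lambda(t_1-t)}\ge1$. We set
\[
|h|_E=\|\e h\|_{L^2(I;E)},\qquad |h|=|h|_{L^2(\Omega)},\qquad \nn h=\lambda^{1/2}|h|+|\eps\nabla h| ,
\]
and we denote by $\langle\cdot,\cdot\rangle$ the scalar product associated with $|\cdot|$. Perturbations of $U^a$ are written $W=(\varrho,v,\vartheta)$. They satisfy the homogeneous boundary conditions, namely $\vartheta=0$ and (D) or (N). Solutions and sources $F=(F_1,F_2,F_3)$ are measured by
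\begin{align*}
\|W\|_\cX&=\sup_I\e\|W\|_{H^2}+|\varrho|_{H^2}+|(v,\vartheta)|_{H^3}+|\partial_tW|_{H^1},\\
\|F\|_\cY&=\sup_I\e\|F\|_{L^2}+|F_1|_{H^2}+|(F_2,F_3)|_{H^1}+|\partial_tF_2|_{\V'}+|\partial_tF_3|_{H^{-1}} .
\end{align*}
Constants do not depend on $\eps$, $\lambda$ or $I$. We write $A\preceq B$ for $A\le C\eps^{-k}B$, where $k$ is an absolute constant.

\section{Overdetermined ground states}\label{ground}

Here are some ground states which satisfy (C) with $f=0$.
\begin{enumerate}
\item A gas at rest with constant pressure and arbitrary entropy $s^0(x)$, in any domain and for any $T$.
\item The solution issued from smooth data with $u=0$ and $p$ constant near $\Gamma$, in any domain, until a wave reaches the wall.
\item Any smooth radial flow in a ball or a shell, and any smooth plane flow normal to the walls of the slab, on its whole interval of existence. In general $\partial_tp^0\ne0$ on $\Gamma$, so the second condition in \eqref{sueur} fails. The wall temperature and the perturbations need not be symmetric.
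\item In case (N), every flow which satisfies the first condition in \eqref{sueur}, for instance a shear flow in the slab.
\end{enumerate}
Two simple ground states satisfy (T) but not (C). One is a polytropic gas at rest in the slab under gravity. The other is a polytropic gas in rigid rotation in a disc, in case (N) with $f=0$. Theorem \ref{instab} applies when the floor, respectively the rim, is hotter than the gas.

\section{WKB expansions}\label{wkb}

\subsection{The leading profile}

\begin{lem}\label{leading}
Problem \eqref{prof} has a solution on $[0,T]$ for every $\theta_w$. One can prescribe any smooth initial value of $S$ which is rapidly decreasing to $s^0|_\Gamma$ and satisfies the compatibility conditions at $t=z=0$.
\end{lem}

\begin{proof}
We follow a trajectory of $u^0$ on $\Gamma$. Along it $s^0$ is constant. Let $J$ be the area factor of this flow, so that $\dot J=J\dv_\Gamma u^0$. We use the mass coordinate $\mathsf m=J\int_0^zR\,dz$. The first equation of \eqref{prof} means that $\Y\mathsf m=0$, and the second becomes
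\[
\Theta\,\partial_tS=J^2\,\partial_{\mathsf m}(\kappa R\,\partial_{\mathsf m}\Theta).
\]
This is a scalar equation $\partial_tS=A(t,S)\partial_{\mathsf m}^2S+B(t,S)(\partial_{\mathsf m}S)^2$ on the half-line, with $A>0$ and with Dirichlet data. The maximum principle bounds $S$ by its data. Such an equation has a global smooth solution with bounded derivatives when the data are smooth and compatible \cite[Chapters V and VI]{LSU}. The function $S-s^0$ and its derivatives with respect to the trajectory solve linear parabolic equations. Energy estimates with polynomial weights then give the smoothness in $y$ and the rapid decay.

We recover $z=J^{-1}\int_0^{\mathsf m}R^{-1}d\mathsf m$ and $\w=\partial_tz$. The change of variable $\mathsf m\mapsto z$ is affine up to an element of $\cP$, so it preserves $\cP$. To get one solution for a given $\theta_w$, extend the coefficients and the boundary value of $S$ to negative times, with this value equal to $s^0$ in the past, and start from $S=s^0$.
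\end{proof}

Comparing \eqref{prof} with the mass equation of the ground state, we see that $\partial_z\w-\partial_n(u^0\cdot n)|_\Gamma\in\cP$.

\subsection{Proof of Theorem \ref{formal}}
The series $\sum\eps^j\un V^j$ must solve \eqref{NSF} formally. For $j\ge1$ this gives the linearized Euler system for $\un V^j$, with a source depending on the previous terms.

Near $\Gamma$ we replace the $\un V^j$ by their Taylor series in $\varphi=\eps z$. The full series then has coefficients of the form polynomial in $z$ plus element of $\cP$. It must solve the system written in the variables $(t,y,z)$, and the boundary conditions. Its polynomial part already solves this system. After subtraction, all the equations therefore take place in $\cP$.

We write $u\cdot n=\eps\w^\eps$ and $p=p^0|_\Gamma+\eps\pi^\eps$. The system for $(\theta,u_{\rm tan},\w^\eps,\pi^\eps)$ is then regular in $\eps$. At order zero we take $u_{\rm tan}=u^0|_\Gamma$, and we find \eqref{prof} together with
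\begin{equation}\label{order0}
(1-R/\rho^0)\,\nabla_\Gamma p^0=0,\qquad \partial_z\tilde p^1=-g\,(R-\rho^0).
\end{equation}
The first equation holds by (T), and the second defines $\tilde p^1\in\cP$. The profile $\w$ defines $\tilde u^1\cdot n\in\cP$ by
\[
\w=z\,\partial_n(u^0\cdot n)+\tilde u^1\cdot n-\tilde u^1\cdot n|_{z=0}.
\]

Let $j\ge1$. Assume that the terms of index less than $j$ are known, as well as $\tilde p^j$ and $\tilde u^j\cdot n$. The equations of order $j$ are the linearization of those of order zero, with known sources. We solve them in four steps.

\emph{Step 1.} We solve the linearized Euler system for $\un V^j$, with $\un u^j\cdot n=-\tilde u^j\cdot n|_{z=0}$ on $\Gamma$.

\emph{Step 2.} At order zero, $\partial_zu_{\rm tan}$ and $(\X_{u^0}u^0-f)_{\rm tan}$ vanish. Hence the tangential momentum equation decouples. It has the form
\[
R\,\Y\tilde u^j_{\rm tan}-\partial_z(\mu\,\partial_z\tilde u^j_{\rm tan})+(\text{order zero terms in }\tilde u^j_{\rm tan})=\text{known element of }\cP .
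\]
The boundary condition prescribes $\tilde u^j_{\rm tan}|_{z=0}$ in case (D), and $\partial_z\tilde u^j_{\rm tan}|_{z=0}$ in case (N).

\emph{Step 3.} Put $\dot S=\tilde\theta^j/\theta_s$ and $\dot\w=\tilde u^{j+1}\cdot n-\tilde u^{j+1}\cdot n|_{z=0}$. The mass and entropy equations are
\begin{gather*}
\Y(\rho_s\dot S/R)+\dot\w\,\partial_z\log R+\partial_z\dot\w=h_1,\\
R\Theta(\Y\dot S+\dot\w\,\partial_zS)+(\rho\theta)_s\dot S\,\Y S-\partial_z^2(\kappa\theta_s\dot S)=h_2,
\end{gather*}
with $h_1,h_2\in\cP$ and with $\dot S|_{z=0}$ prescribed. We look for a solution
\[
\dot\w=\Y\zeta-\zeta\partial_z\w,\qquad \dot S=\sigma-\zeta\partial_zS,\qquad \zeta|_{z=0}=0 .
\]
Since $[\Y,\zeta\partial_z]=\dot\w\partial_z$, the equations become, by \eqref{prof},
\begin{gather*}
\Y(\rho_s\sigma/R+\partial_z\zeta)=h_1,\\
R\Theta\,\Y\sigma+(\rho\theta)_s\sigma\,\Y S-\partial_z^2(\kappa\theta_s\sigma)+\partial_z^2\zeta\,\partial_z\mathsf K(\Theta)+2\partial_z\zeta\,\partial_z^2\mathsf K(\Theta)=h_2 .
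\end{gather*}
The first gives $\partial_z\zeta=-\rho_s\sigma/R+h_3$ for some $h_3\in\cP$. The second is then a scalar linear parabolic equation for $\sigma$, with Dirichlet data. From its solution we obtain $\dot S\in\cP$ and $\partial_z\dot\w\in\cP$. This defines $\tilde\theta^j$ and $\tilde u^{j+1}\cdot n$.

\emph{Step 4.} The normal momentum equation gives $\partial_z\tilde p^{j+1}\in\cP$, hence $\tilde p^{j+1}$.

\smallskip
All these linear problems have smooth solutions on $[0,T]$. Indeed, we may extend them to negative times with data vanishing in the past, so that no compatibility condition appears. The parabolic ones have bounded coefficients in the mass coordinate, where $\Y=\partial_t$, and they are solved in $\cP$ by weighted energy estimates. The problem of Step 1 is symmetric hyperbolic in the variables $(p,u,s)$, with a conservative boundary condition and a boundary matrix of constant rank on $\Gamma$. Such a problem has a smooth solution for smooth data vanishing in the past \cite{Gu}.

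Finally we sum the series by Borel's method, keeping the $j$-th term only for $\eps\le\eps_j$, where $\eps_j$ decreases fast enough. The Dirichlet conditions hold exactly. In case (N) the stress condition holds up to $O(\eps^\infty)$, and we correct it by adding to $u^a$ a field $\varphi h$ with $h=O(\eps^\infty)$. \qed

\smallskip
Under the additional assumptions of Theorem \ref{main}, we can choose $U^a(0)=U^0(0)$. Indeed, by finite speed of propagation the ground state is constant near $\{0\}\times\Gamma$, and $\tilde\theta^0$ vanishes for small $t$. By induction, each problem above has data vanishing near the corner, and can be solved with zero initial value. Then $\un V^j$ vanishes near the corner, and $\tilde V^j$ vanishes for small $t$.

\section{Reduction of the linearized system}\label{red}

We assume (T), and that $\lambda$ is larger than a suitable constant $\lambda_0$. Let $W\in\cX$ solve $LW=F$ on $I$. For a function $a$ of the state we write $a'=a_\rho\varrho+a_\theta\vartheta$, and we put $q=p'$. The system reads
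\begin{align}
&D\varrho+\dv(\rho v)+\varrho\dv u=F_1,\label{L1}\\
&\rho Dv+\nabla q-\eps^2\dv\bS(v)+\varrho(Du-f)=\A\{F,v,\eps\varrho,\eps\vartheta\}+\eps\dv\A\{\eps\vartheta\},\label{L2}\\
&\rho c_v(D\vartheta+v\cdot\nabla\theta)+\theta p_\theta\dv v+(\rho c_v)'D\theta+(\theta p_\theta)'\dv u-\eps^2\Delta(\kappa\vartheta)\label{L3}\\
&\hspace{7cm}=\A\{F,\eps\nabla v,\eps\varrho,\eps\vartheta\}.\notag
\end{align}
We introduce
\[
\mathsf d=\e(t_0)\|W(t_0)\|_{L^2}+|F|,\qquad \Sigma=\mathsf d+\nn v+\lambda^{1/2}\eps\,|(\varrho,\vartheta)| .
\]
A term is called \emph{negligible} if it acts on test functions $\phi$ by $\int(G\phi+G'\cdot\eps\nabla\phi)$, with
\[
|G|+\lambda^{1/2}|G'|\le C\Sigma .
\]
We write $\approx$ for equality up to a negligible term. In the mass equation we require $G'=0$. The temperature equation is tested on $H^1_0$. The momentum equation is tested on $\V$, and $-\dv\bS(\cdot)$ is understood as the form $\int\bS(\cdot):\nabla\phi$. The right-hand sides of \eqref{L1}--\eqref{L3} are negligible, and the product of a negligible term by an element of $\A$ is negligible.

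\subsection{The displacement}
We define $\xi$ by
\[
D\xi=v+\xi\cdot\nabla u,\qquad \xi(t_0)=0 .
\]
This equation is $\partial_t\xi+[u,\xi]=v$. Hence $\xi$ is tangent to $\Gamma$, and it vanishes on $\Gamma$ in case (D). Transport estimates for $\xi$ and $\eps\nabla\xi$ give
\begin{equation}\label{xi}
\nn\xi\le C\Sigma/\lambda .
\end{equation}
For any function $h$ we have
\begin{equation}\label{ident}
D(\xi\cdot\nabla h)=v\cdot\nabla h+\xi\cdot\nabla Dh,\qquad D\dv\xi=\dv v+\xi\cdot\nabla\dv u .
\end{equation}
We put $\Xi=\eps^{-1}b\,\xi\cdot n$, which vanishes on $\Gamma$, and we take as new unknowns
\[
r=\varrho/\rho-\beta\,\Xi,\qquad w=v+\xi\dv u,\qquad \tau=\vartheta+\Xi .
\]
Then $q=\rho p_\rho r+p_\theta\tau$. Since $\nabla\rho=-\rho\beta\nabla\theta+\nabla p/p_\rho$, we also have
\begin{equation}\label{lag}
\varrho+\xi\cdot\nabla\rho=\rho r+\A\{\xi\},\qquad \vartheta+\xi\cdot\nabla\theta=\tau+\A\{\xi\}.
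\end{equation}
Note that the operators $D$ and $\eps^2\Delta$, applied to a term $\A\{\xi\}$, give negligible terms.

\begin{prop}\label{lagr}
There are functions $H_j=\B\{\xi,\eps\nabla\xi\}$ and an operator
\[
\mathcal H(r,\tau)=\rho c_vD\tau-\theta p_\theta Dr-\eps^2\dv(\kappa\nabla\tau)+\A\{r,\tau\}+\eps\dv\A\{r,\tau\},
\]
with coefficients independent of $W$, such that
\begin{gather*}
(D+\dv u)r+\dv w\approx0,\qquad \rho Dw+\nabla q-\eps^2\dv\bS(w)+\varrho(Du-f)\approx0,\\
\mathcal H(r,\tau)\approx\rho c_p\sum_jZ_jH_j .
\end{gather*}
\end{prop}

\begin{proof}
\emph{Step 1: mass and momentum.} Let $m=r+\dv\xi$. We divide \eqref{L1} by $\rho$, and we add the derivative along $\xi$ of the relation $D\log\rho+\dv u=O(\eps^\infty)$. By \eqref{ident} and \eqref{lag} this gives $Dm=\A\{F_1,v,\xi,\eps\varrho\}$. Hence
\begin{equation}\label{m}
|Dm|+\lambda^{1/2}|m|\le C\Sigma .
\end{equation}
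By \eqref{ident} we have $(D+\dv u)\dv\xi=\dv w$. Therefore $(D+\dv u)r+\dv w=(D+\dv u)m$, which is the first equation. The second one follows from \eqref{L2}, because $w-v=\A\{\xi\}$.

\emph{Step 2: temperature.} The WKB solution satisfies $\rho c_vD\theta+\theta p_\theta\dv u-\eps^2\Delta\mathsf K(\theta)\in\eps^2\A$. We add the derivative of this relation along $\xi$ to \eqref{L3}. By \eqref{ident} and \eqref{lag} we get
\[
\rho c_vD\tau+\theta p_\theta D\dv\xi-\eps^2\Delta(\kappa\tau)+\A\{r,\tau\}+\mathcal C\approx0,\qquad
\mathcal C:=\eps^2[\Delta,\xi\cdot\nabla]\mathsf K(\theta).
\]
By \eqref{m} we may replace $D\dv\xi$ by $-Dr$.

\emph{Step 3: the commutator is a tangential divergence.} We sum over repeated indices from $1$ to $d$. By \eqref{normal} and \eqref{xi} there are $k_1,k_2\in\B$ such that
\[
\mathcal C=\eps^2\partial_i(\partial_i\xi_j\,\partial_j\mathsf K)+\eps^2\partial_i\xi_j\,\partial_i\partial_j\mathsf K
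\approx\eps\partial_i(k_1n_j\partial_i\xi_j)+k_2\,n_in_j\partial_i\xi_j .
\]
In the collar $\partial_i=Z_i+n_i\partial_n$, and so $n\cdot\partial_n\xi=\dv\xi-Z_j\xi_j$. Therefore
\[
n_j\partial_i\xi_j=n_jZ_i\xi_j-n_iZ_j\xi_j+n_i(m-r).
\]
The terms containing $m$ are negligible by \eqref{m}. In the terms containing a field $Z$, we move this field to the left. By \eqref{comm}, the errors are of the form $\A\{\xi,\eps\nabla\xi\}$, hence negligible. We obtain
\begin{equation}\label{C}
\mathcal C\approx-\rho c_p\sum_{j\le d}Z_jH_j+\A\{r\}+\eps\dv\A\{r\},\qquad H_j=\B\{\xi,\eps\nabla\xi\}.
\end{equation}
We set $H_j=0$ for $j>d$, and the proof is complete.
\end{proof}

\subsection{The corrector}
The source $\sum Z_jH_j$ is still of size $\eps^{-1}$. We absorb it by a perturbation $(r,\tau)=(-\beta\psi,\psi)$, which does not change the pressure. We have
\[
\mathcal H(-\beta\psi,\psi)=\rho c_p\,P\psi,\qquad P=D-\alpha\eps^2\Delta+\A\{1,\eps\nabla\},\qquad \alpha=\frac{\kappa}{\rho c_p}.
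\]
Let $\eta=(\eta_1,\dots,\eta_{2d})$ solve the parabolic system
\begin{equation}\label{eta}
P\eta_k+\sum_jc_{jk}\eta_j=H_k,\qquad \eta|_\Gamma=0,\qquad \eta(t_0)=0,
\end{equation}
and put $\psi=\sum_kZ_k\eta_k$. Since the $Z_k$ are tangent, $\psi$ vanishes on $\Gamma$.

\begin{lem}\label{corr}
With $\omega=1+\varphi/\eps$, we have
\begin{gather}
\lambda|\eta|+\lambda^{1/2}|\omega\,\eps\nabla\eta|+|\eps^2\nabla^2\eta|\le C\Sigma/\lambda,\label{eta1}\\
\lambda|D\eta|+\lambda^{1/2}|\eps\nabla D\eta|+|D^2\eta|\le C\Sigma .\label{eta2}
\end{gather}
Moreover there is a vector field $w_1=\A\{\eta,D\eta\}$, vanishing on $\Gamma$ and at $t=t_0$, such that
\begin{equation}\label{psi}
P\psi\approx\sum_kZ_kH_k,\qquad (D+\dv u)(\beta\psi)\approx\dv w_1 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{xi} and the form of $H$, we have $|\omega H|\le C\Sigma/\lambda$, $|DH|\le C\Sigma$ and $H(t_0)=0$. Since $u$ is tangent to $\Gamma$, the functions $D\omega$ and $\eps\nabla\omega$ are $O(\omega)$. Testing \eqref{eta} with $\omega^2\eta$ bounds the first two terms of \eqref{eta1}.

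Next we test with $-\eps^2\Delta\eta$. Since $D\eta=0$ on $\Gamma$ and $\nabla u$ is bounded,
\[
-\eps^2\int_\Omega D\eta\cdot\Delta\eta=\frac12\frac d{dt}\|\eps\nabla\eta\|_{L^2}^2+O(\|\eps\nabla\eta\|_{L^2}^2).
\]
This bounds $|\eps^2\Delta\eta|$, and hence $|\eps^2\nabla^2\eta|$, by $C|H|$.

The function $D\eta$ solves \eqref{eta} with the source $DH+\A\{\eta,\eps\nabla\eta,\eps^2\nabla^2\eta\}$ and with zero initial and boundary values. The same two estimates and the equation give \eqref{eta2}.

By \eqref{comm},
\[
P\psi=\sum_kZ_k\Big(P\eta_k+\sum_jc_{jk}\eta_j\Big)+\A\{\eta,\eps\nabla\eta,\eps^2\nabla^2\eta\},
\]
which is the first relation in \eqref{psi}. Similarly, $(D+\dv u)(\beta\psi)$ is the sum of $\A\{\eps\nabla\eta\}$ and of terms $aZ_kh$, where $a\in\A$ and $h$ is a component of $\eta$ or $D\eta$. Regarding $Z_k$ as a vector, we have $aZ_kh=\dv(ah\,Z_k)+\A\{h\}$. We take for $w_1$ the sum of the vectors $ah\,Z_k$.
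\end{proof}

We can now write the reduced system. We put
\[
r_2=r+\beta\psi,\qquad w_2=w-w_1,\qquad \tau_2=\tau-\psi,\qquad \vartheta_1=\psi-\Xi .
\]
Then $w_2\in\V$, the functions $\tau_2$ and $\vartheta_1$ vanish on $\Gamma$, and
\begin{equation}\label{back}
\varrho=\rho(r_2-\beta\vartheta_1),\qquad \vartheta=\tau_2+\vartheta_1,\qquad q=\rho p_\rho r_2+p_\theta\tau_2 .
\end{equation}
At $t=t_0$ we have $(r_2,w_2,\tau_2)=(\varrho/\rho,v,\vartheta)$ and $\vartheta_1=0$. By \eqref{xi}, \eqref{eta1} and \eqref{eta2},
\begin{equation}\label{small}
\nn{v-w_2}\le C\lambda^{-1/2}\Sigma,\qquad \nn{\eps\vartheta_1}+\lambda^{1/2}|(\eps+\varphi)\vartheta_1|\le C\Sigma/\lambda .
\end{equation}
By \eqref{eta2}, the terms $Dw_1$ and $\eps^2\dv\bS(w_1)$ are negligible. By (T), we have $Du-f=g\,n+O(\eps+\varphi)$. Hence Proposition \ref{lagr} and Lemma \ref{corr} give
\begin{equation}\label{reduced}
\left\{\begin{aligned}
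&(D+\dv u)r_2+\dv w_2\approx0,\\
&\rho Dw_2+\nabla(\rho p_\rho r_2+p_\theta\tau_2)-\eps^2\dv\bS(w_2)+\A\{r_2\}\approx\rho\beta g\,\vartheta_1\,n,\\
&\mathcal H(r_2,\tau_2)\approx0 .
\end{aligned}\right.
\end{equation}
The only singular term left is the buoyancy force in the second equation.

\section{Stability}\label{st}

\subsection{$L^2$ estimate}

\begin{theo}\label{L2th}
Assume that one of the following holds.
\begin{itemize}
\item[(a)] Condition \textup{(C)} is satisfied and $\lambda=\lambda_0$, where $\lambda_0$ is a large enough constant.
\item[(b)] Condition \textup{(T)} is satisfied, $I$ lies in a fixed compact interval $I_0$, and $\lambda=\Lambda_0/\sqrt\eps$ with a constant $\Lambda_0>\max_{I_0}\Lambda$.
\end{itemize}
Then, for small $\eps$, the solutions $W\in\cX$ of $LW=F$ satisfy
\[
|v|+|q|+\eps|(\varrho,\vartheta)|\le C\big(\e(t_0)\|W(t_0)\|_{L^2}+|F|\big).
\]
\end{theo}

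\begin{proof}
Let $M=\lambda^{1/2}|r_2|+\nn{w_2}+\nn{\tau_2}$. By \eqref{back} and \eqref{small} we have $\Sigma\le C(\mathsf d+M+\lambda^{-1/2}\Sigma)$. Hence $\Sigma\le C(\mathsf d+M)$, and it suffices to prove that $M\le C\mathsf d$.

We eliminate $Dr_2$ from the third equation of \eqref{reduced} by means of the first. We then test the three equations with $\rho p_\rho r_2$, $w_2$ and $\tau_2/\theta$. The acoustic terms add up to $\dv(qw_2)$, whose integral vanishes. A negligible term contributes at most $C\lambda^{-1/2}\Sigma M$, and the lower order terms at most $C\lambda^{-1/2}M^2$. With \eqref{korn} we obtain
\begin{equation}\label{energy}
\lambda|\sqrt\rho\,w_2|^2+c\big(\lambda|(r_2,\tau_2)|^2+|\eps\nabla(w_2,\tau_2)|^2\big)
\le\langle\rho\beta g\,\vartheta_1,w_2\cdot n\rangle+C\mathsf d^2+C\lambda^{-1/2}M^2 .
\end{equation}

\emph{Case} (a). Here $g=O(\varphi)$, so the buoyancy force is negligible by \eqref{small}. Thus $M^2\le C\mathsf d^2+C\lambda^{-1/2}M^2$, and we conclude by taking $\lambda_0$ large.

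\emph{Case} (b). We need an equation for $\vartheta_1$. By \eqref{ident} and the definition of $\mathcal C$,
\[
(D-\alpha\eps^2\Delta)\Xi\approx v\cdot\nabla\theta-\frac{\mathcal C}{\rho c_p}+\eps^{-1}\A\{\xi,\eps\nabla\xi\}.
\]
We subtract this from the first relation in \eqref{psi}, and we use \eqref{C} with $r=r_2-\beta\psi$. This gives
\[
(D-\alpha\eps^2\Delta)\vartheta_1+v\cdot\nabla\theta\approx\A\{r_2\}+\eps\dv\A\{r_2\}+\eps^{-1}\A\{\xi,\eps\nabla\xi,\eps\nabla\eta,\eps^2\nabla^2\eta\}.
\]
Let $\zeta=\sqrt\eps\,\vartheta_1$. Since $\lambda=\Lambda_0/\sqrt\eps$, we have $\nn\zeta\le C\Sigma$ by \eqref{small}. After multiplication by $\sqrt\eps$, the last term above is negligible by \eqref{xi} and \eqref{eta1}. So is $\eps^{-1/2}(v-w_2)$, by \eqref{small}. We test with $\phi\zeta$, where $\phi\in\A$ is bounded below by a positive constant, and we find
\[
\lambda|\sqrt\phi\,\zeta|^2\le-\eps^{-1/2}\langle\phi b\,\zeta,w_2\cdot n\rangle+C\mathsf d^2+C\lambda^{-1/2}M^2 .
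\]
We add this to \eqref{energy}. With $a=\beta g$, the singular terms combine into $\eps^{-1/2}\langle(\rho a-\phi b)\zeta,w_2\cdot n\rangle$. We choose
\[
\phi=\rho\,\sqrt{\frac{a^2+\delta^2}{b^2+\delta^2}},\qquad \delta>0 .
\]
As $\delta\to0$, the quotient $|\rho a-\phi b|/\sqrt{\rho\phi}$ tends uniformly to $2\sqrt{(-ab)_+}$. Since $\partial_zR=-R\beta\,\partial_z\Theta$, we have $-ab\le\Lambda(t)^2+O(\eps)$. We fix $\delta$ so small that, for small $\eps$, the quotient is at most $2\Lambda_1$ with a constant $\Lambda_1<\Lambda_0$. The singular terms are then bounded by
\[
\frac{\Lambda_1}{\Lambda_0}\,\lambda\big(|\sqrt\rho\,w_2|^2+|\sqrt\phi\,\zeta|^2\big),
\]
and they are absorbed by the left-hand side. Again $M^2\le C\mathsf d^2+C\lambda^{-1/2}M^2$, and $\lambda\to\infty$ as $\eps\to0$.
\end{proof}

\subsection{Higher order estimates}
From now on we may lose fixed powers of $\eps$, but we may not change $\lambda$. We enlarge $\lambda_0$ if necessary. For a field $\bar v$ tangent to $\Gamma$, we put $\|\bar v\|_*=\|\bar v\|_{L^\infty(I;H^2)}+\|\bar v\|_{L^2(I;H^3)}$.

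\begin{prop}\label{high}
There is an absolute constant $k_1$ with the following property. Assume \textup{(a)} or \textup{(b)}, let $\eps$ be small, and let $\|\bar v\|_*\le\eps^{k_1}$. For $F\in\cY$, and for $W_{\rm in}\in H^2$ satisfying the boundary conditions, the problem
\begin{equation}\label{lin}
LW+(\bar v\cdot\nabla\varrho,0,0)=F,\qquad W(t_0)=W_{\rm in}
\end{equation}
has a unique solution in $\cX$, and $\|W\|_\cX\le\eps^{-k_1}\big(\e(t_0)\|W_{\rm in}\|_{H^2}+\|F\|_\cY\big)$.
\end{prop}

\begin{proof}
For fixed $\eps$, existence and uniqueness follow in the usual way by solving alternately the transport equation for $\varrho$ and the parabolic system for $(v,\vartheta)$ on short intervals. To prove the estimate we put
\[
\mathsf d_2=\e(t_0)\|W_{\rm in}\|_{H^2}+\|F\|_\cY,\qquad
\ell=\mathsf d_2+|\varrho|_{H^1}+|(v,\vartheta)|_{H^2}+\|\bar v\|_*\|W\|_\cX .
\]
We will show in three steps that $\|W\|_\cX\preceq\ell$.

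\emph{Step 1: time derivatives.} The equations give $|\partial_tW|\preceq\ell$ and $\e(t_0)\|\partial_t(v,\vartheta)(t_0)\|_{L^2}\preceq\ell$. We differentiate in time the weak form of the two parabolic equations, and we test with $\partial_t(v,\vartheta)$. The term containing $\nabla\partial_t\varrho$ is integrated by parts, using $\partial_tv\cdot n=0$. All the terms other than the principal ones are $\preceq\ell\,(\ell+|\partial_t(v,\vartheta)|_{H^1})$. By \eqref{korn} we get $|\partial_t(v,\vartheta)|_{H^1}\preceq\ell$.

The temperature equation contains no derivative of $\varrho$. The momentum equation becomes
\begin{equation}\label{ell}
-\Delta v-\nu\nabla\dv v+\eps^{-2}\gamma\nabla\varrho=G,\qquad |G|_{H^1}\preceq\ell,
\end{equation}
with $\nu=1+\mu_1/\mu\ge0$ and $\gamma=p_\rho/\mu>0$. After the dilation $x\mapsto x/\eps$, the principal coefficients and the boundary are uniformly smooth. Elliptic regularity therefore gives
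\begin{equation}\label{H3}
|\vartheta|_{H^3}\preceq\ell,\qquad |v|_{H^3}\preceq\ell+|\varrho|_{H^2}.
\end{equation}

\emph{Step 2: a sign condition.} Let $\cD$ be one of the operators $\Delta$ and $Z_iZ_j$. We claim that
\begin{equation}\label{sign}
-\langle\gamma\,\cD\varrho,\cD\dv v\rangle\preceq\ell\,(\ell+|\varrho|_{H^2}).
\end{equation}
The divergence of \eqref{ell} gives $|(1+\nu)\Delta\dv v-\eps^{-2}\gamma\Delta\varrho|\preceq\ell$. This proves \eqref{sign} for $\cD=\Delta$.

Let $\cD=Z_iZ_j$. In case (D), the field $h=\cD v$ belongs to $H^1_0$. By \eqref{ell},
\[
\big|-\Delta h-\nabla(\nu\dv h)+\eps^{-2}\nabla(\gamma\cD\varrho)\big|_{H^{-1}}\preceq\ell .
\]
Testing with $h$ gives $-\langle\gamma\cD\varrho,\dv h\rangle\preceq\ell^2$. Since $|\cD\dv v-\dv h|\preceq\ell$, we obtain \eqref{sign}.

In case (N), the curl of \eqref{ell} gives $|\Delta\curl v|\preceq\ell$. On $\Gamma$, the boundary condition expresses $\curl v\times n$ (or $\curl v$, if $d=2$) linearly in terms of $v$. Together with $\dv\curl v=0$ if $d=3$, this is an elliptic boundary value problem, so $|\curl v|_{H^2}\preceq\ell$. Then \eqref{ell} gives $|(1+\nu)\nabla\dv v-\eps^{-2}\gamma\nabla\varrho|_{H^1}\preceq\ell$, and \eqref{sign} follows.

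\emph{Step 3: the density.} We apply $\cD$ to the mass equation. Because $\nabla u$ is bounded uniformly in $\eps$, we find
\[
(D+\bar v\cdot\nabla)\cD\varrho+\rho\,\cD\dv v=E_1+E_2,\qquad |E_1|\le C|\varrho|_{H^2},\qquad |E_2|\preceq\ell .
\]
Here the commutator with $\bar v\cdot\nabla$ is bounded in $L^2(\Omega)$ by $C\|\bar v\|_{H^3}\|\varrho\|_{H^2}$, and it is included in $E_2$. We test with $(\gamma/\rho)\cD\varrho$, which is justified by Friedrichs' lemma. The function $D(\gamma/\rho)$ is bounded. By \eqref{sign},
\[
\sup_I\e^2\|\cD\varrho\|_{L^2}^2+\lambda|\cD\varrho|^2\le C|\varrho|_{H^2}^2+C\eps^{-k}\ell^2
\]
for an absolute constant $k$. Next we use the inequality
\[
\|\varrho\|_{H^2}\le C\Big(\sum_\cD\|\cD\varrho\|_{L^2}+\|\varrho\|_{H^1}\Big).
\]
To check it, note that in normal coordinates the right-hand side controls the tangential second derivatives and $\partial_n^2\varrho$. The mixed derivatives follow by a tangential Fourier transform and the inequality $\|h'\|^2\le C\|h\|\,\|h''\|$ in $L^2(\R_+)$.

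Since $\lambda_0\le\lambda\le\eps^{-1}$, we deduce that $|\varrho|_{H^2}\preceq\ell$. Then \eqref{H3} and the mass equation bound $|v|_{H^3}$ and $|\partial_t\varrho|_{H^1}$. The remaining suprema in time follow from the embedding $L^2H^3\cap H^1H^1\subset C H^2$ and the last two displays. Thus $\|W\|_\cX\preceq\ell$.

\emph{Conclusion.} By interpolation, $|\varrho|_{H^1}+|(v,\vartheta)|_{H^2}\le C|W|^{1/3}\|W\|_\cX^{2/3}$. Theorem \ref{L2th}, with $\bar v\cdot\nabla\varrho$ regarded as a source, gives $|W|\preceq\mathsf d_2+\|\bar v\|_*\|W\|_\cX$. Hence $\|W\|_\cX\preceq\mathsf d_2+\|\bar v\|_*\|W\|_\cX$. The last term is absorbed if $k_1$ is large enough.
\end{proof}

\subsection{A fixed point scheme}

\begin{prop}\label{nonlin}
There is an absolute constant $k_2$ with the following property. Assume \textup{(a)} or \textup{(b)}, and let $\eps$ be small. Let $W^b$ be smooth, vanishing near $\Gamma$, with $\|W^b\|_{C^4(I\times\overline\Omega)}\le\eps^{k_2}$. Let $W_{\rm in}\in H^2$ satisfy the boundary conditions, and suppose that
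\[
\delta:=\e(t_0)\|W_{\rm in}\|_{H^2}+\|\cN(U^a+W^b)\|_\cY\le\eps^{2k_2}.
\]
Then \eqref{NSF} has a unique strong solution $U=U^a+W^b+W$ on $I$ with $W(t_0)=W_{\rm in}$, and $\|W\|_\cX\le\eps^{-k_2}\delta$.
\end{prop}

\begin{proof}
We write
\[
\cN(U^a+W^b+W)=\cN(U^a+W^b)+LW+((v^b+v)\cdot\nabla\varrho,0,0)+Q(W).
\]
We claim that, for $W^b$ and $W$ small as in the statement,
\begin{equation}\label{Q}
\|Q(W)\|_\cY\preceq(\|W^b\|_{C^4}+\|W\|_\cX)\,\|W\|_\cX .
\end{equation}
The first component is $Q_1=\varrho\dv(v^b+v)+\dv(\varrho^bv)$, and $H^2$ is an algebra. The other components of $\cN(U)$ are, apart from $\partial_t(u,\theta)$ and $f$, sums of the terms
\[
A(U)\dv\bD u,\quad A(U)\nabla\dv u,\quad A(U)\Delta\theta,\quad A(U)\nabla U,\quad A(U)\nabla(u,\theta)\nabla(u,\theta),
\]
where $A$ is smooth, and scalar in the first three. Their contributions to $Q$ are bounded in $L^\infty L^2$ and in $L^2H^1$ by the product rules $H^2\cdot H^1\subset H^1$ and $H^1\cdot H^1\subset L^2$.

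After a time derivative, the worst terms are $a\dv\bD\partial_tv$, $a\nabla\dv\partial_tv$ and $a\Delta\partial_t\vartheta$, where $a=A(U)-A(U^a)$. One integration by parts, with the boundary conditions, bounds their dual norms by $C\|a\|_{H^2}\|\partial_tW\|_{H^1}$. The other terms lie in $L^2(I;L^{3/2})$, because $H^1\cdot L^2\subset L^{3/2}$, and $L^{3/2}$ embeds in the dual of $H^1$. This proves \eqref{Q}.

We enlarge $k_1$ so that the factor in \eqref{Q} is at most $\eps^{-k_1}$, and we take $k_2=2k_1+1$. Let $\mathcal K$ be the ball $\|\bar W\|_\cX\le\eps^{-k_2}\delta$. To $\bar W\in\mathcal K$ we associate the solution $W$ of \eqref{lin} with the transport field $v^b+\bar v$ and the source $-\cN(U^a+W^b)-Q(\bar W)$. By Proposition \ref{high} and \eqref{Q},
\[
\|W\|_\cX\le\eps^{-k_1}\delta+2\eps\cdot\eps^{-k_2}\delta\le\eps^{-k_2}\delta .
\]
The ball $\mathcal K$ is convex, and it is compact in $C(I;H^1)$. The map $\bar W\mapsto W$ is continuous for this topology, because one can pass to the limit in \eqref{lin} and its solution is unique. Schauder's theorem gives a fixed point. Uniqueness follows, for fixed $\eps$, from the usual $L^2$ estimate on the difference of two strong solutions.
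\end{proof}

\begin{proof}[Proof of Theorems \ref{stab} and \ref{main}]
We apply Proposition \ref{nonlin} in case (a), with $I=[t_0,T]$ and $W^b=0$. The weight $\e$ is bounded and $\|\cN(U^a)\|_\cY=O(\eps^\infty)$. This gives Theorem \ref{stab} with $k=k_2+1$.

Taking $U_{\rm in}=U^a(0)$, we get $U-U^a=O(\eps^\infty)$ in $L^\infty H^2$, hence in $L^\infty$. Theorem \ref{main} now follows from Theorem \ref{formal} and the last paragraph of section \ref{wkb}.
\end{proof}

\section{Instability}\label{ins}

We put $\Lambda_*=\Lambda(t_*)>0$. By Theorem \ref{L2th} (b), near $t_*$ the linearized solutions grow at most at a rate close to $\Lambda_*/\sqrt\eps$. We first show that this rate is attained.

\subsection{Growing modes}

\begin{lem}\label{mode}
Let $C_0>0$, $N_0$ and $m$ be given. For small $\eps$ there is a smooth $W^\sharp$, vanishing near $\Gamma$, such that for $0\le\mathsf t=(t-t_*)/\sqrt\eps\le C_0|\log\eps|$ we have
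\[
\|LW^\sharp(t)\|_{C^4}\le\eps^{N_0},\qquad
\|W^\sharp(t)\|_{C^j}\le\eps^{-2j-1}e^{\Lambda_*\mathsf t}\quad(j\le m),\qquad
\|v^\sharp(t)\|_{L^2}\ge\eps^3e^{\Lambda_*\mathsf t}.
\]
The $C^j$ norms include the time derivatives.
\end{lem}

\begin{proof}
\emph{Step 1: scaling.} Let the supremum defining $\Lambda_*$ be attained at $(y_*,z_*)$. Let $y(t)\in\Gamma$ be the trajectory of $u^0$ with $y(t_*)=y_*$. We choose orthonormal axes with $e_d=n(y_*)$, and we set
\[
h=\eps^{1/6},\qquad t=t_*+h^3\mathsf t,\qquad x=y(t)+h^6\mathsf x,\qquad q=h^6\mathsf q,\qquad v=h^3\mathsf v .
\]
Let $\sigma=s'$ be the entropy perturbation, so that $\varrho=\rho_s\sigma+h^6\rho_p\mathsf q$. Up to $O(\eps^\infty)W$, the equation $LW=0$ is equivalent to the linearization of \eqref{NSF}. This has the form
\begin{gather*}
\mathsf D\varrho+\dv_{\mathsf x}(\rho\mathsf v)=h^3(\cdots),\qquad
\rho\mathsf D\mathsf v+\nabla_{\mathsf x}\mathsf q+\varrho(Du-f)=h^3(\cdots),\\
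\mathsf D\sigma+\mathsf v\cdot\nabla_{\mathsf x}s=h^3(\cdots),\qquad
\mathsf D=\partial_{\mathsf t}+h^3\,\frac{u-\dot y}{\eps}\cdot\nabla_{\mathsf x}.
\end{gather*}
The dots stand for operators of order at most two in $\mathsf x$, applied to $(\mathsf q,\mathsf v,\sigma)$.

On compact subsets of $\{\mathsf x_d>0\}$, the quantities $\varphi(x)/\eps$ and $(u^0-\dot y)/\eps$ are smooth functions of $(h^3\mathsf t,h,\mathsf x)$. By \eqref{WKB}, all the coefficients therefore have expansions in powers of $h$, whose terms are polynomial in $\mathsf t$ and smooth in $\mathsf x$. For $h=0$ we have $\rho=R$, $s=S$ and $Du-f=ge_d$, evaluated at $(t_*,y_*,\mathsf x_d)$.

\emph{Step 2: formal solution.} We look for
\[
(\mathsf q,\mathsf v_1,\mathsf v_2,\dots,\mathsf v_d,\sigma)=e^{i\mathsf x_1/h}\,(h\hat q,h\hat v_1,\hat v_2,\dots,\hat v_d,\hat\sigma).
\]
The right-hand sides above are then of order $h$. The system for the amplitudes is a formal series $\sum h^jL_j$ of differential operators, and the components of $L_0$ are
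\[
iR\hat v_1+\rho_s\partial_{\mathsf t}\hat\sigma+\sum_{k\ge2}\partial_k(R\hat v_k),\qquad i\hat q,\qquad
R\,\partial_{\mathsf t}\hat v_k+\delta_{kd}\,g\rho_s\hat\sigma\ \ (k\ge2),\qquad \partial_{\mathsf t}\hat\sigma+\hat v_d\,\partial_zS .
\]
The first two determine $\hat v_1$ and $\hat q$. The others are ordinary differential equations in $\mathsf t$. The block for $(\hat v_d,\hat\sigma)$ has the eigenvalues $\pm\Lambda^\sharp(\mathsf x_d)$, where $(\Lambda^\sharp)^2=g\,\partial_zR/R$.

Let $0<\delta_0<\min(\Lambda_*,1/(12C_0))$. We choose a closed ball $B\subset\{\mathsf x_d>0\}$, near the plane $\mathsf x_d=z_*$, on which $\Lambda_*-\delta_0\le\Lambda^\sharp\le\Lambda_*$. Consider the class of amplitudes supported in $B$ whose derivatives are all bounded by $e^{\Lambda_*\mathsf t}$ times a polynomial in $\mathsf t$. Each $L_j$ preserves this class. By Duhamel's formula, $L_0$ has a right inverse on it.

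We start from the element of the kernel of $L_0$ given by
\[
\hat v_d=\chi(\mathsf x)e^{\Lambda^\sharp\mathsf t},\qquad \hat\sigma=-\hat v_d\,\partial_zS/\Lambda^\sharp,\qquad \hat q=0,\qquad \hat v_k=0\ \ (1<k<d),
\]
where $0\ne\chi\in C_c^\infty(B)$ is real. We then solve successively for the higher order amplitudes in the same class.

\emph{Step 3: estimates.} We truncate at an order $J$ and take the real part. The error in the equations is $h^Je^{\Lambda_*\mathsf t}$ times a polynomial in $\mathsf t$ and a fixed power of $\eps^{-1}$. Since $e^{\Lambda_*\mathsf t}\le\eps^{-C_0\Lambda_*}$, the first estimate holds for $J$ large. Each derivative in $(t,x)$ costs at most $\eps^{-7/6}$, which gives the second estimate.

Finally $e^{-\delta_0\mathsf t}\ge h^{1/2}$, so the leading amplitude dominates the others. Hence $\|v^\sharp(t)\|_{L^2}\ge c\,\eps^{1/2+d/2}h^{1/2}e^{\Lambda_*\mathsf t}$, which gives the third estimate.
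\end{proof}

\subsection{Proof of Theorem \ref{instab}}
Let $K_1$ be an absolute constant, to be fixed below, and let $N'=\max(N+2m+1,K_1+1)$. We define $t_\eps$ by
\[
\eps^{N'}e^{\Lambda_*(t_\eps-t_*)/\sqrt\eps}=\eps^{K_1}.
\]
We work on $I=[t_*,t_\eps]$ with $\lambda=2\Lambda_*/\sqrt\eps$. Since $\Lambda$ is continuous, assumption (b) holds for small $\eps$.

We take $W^b=\eps^{N'}W^\sharp$, where $W^\sharp$ is given by Lemma \ref{mode} with $C_0=N'/\Lambda_*$, $N_0=2N'$ and $\max(m,4)$ derivatives. Then $\|W^b(t_*)\|_{H^m}\le\eps^N$, after increasing $N'$ by one if necessary, and
\[
\|W^b(t)\|_{C^4}\le\eps^{K_1-9}\,\e(t)^{-1/2}.
\]
We have $\e\le\eps^{-2(N'-K_1)}$ on $I$. The terms $\cN(U^a)$ and $LW^b$ are therefore $O(\eps^{2K_1})$ in $\cY$. The rest of $\cN(U^a+W^b)$ is quadratic in $W^b$, and its norm in $\cY$ is $\preceq\sup_I\e(t)\|W^b(t)\|_{C^4}^2$. Hence
\[
\|\cN(U^a+W^b)\|_\cY\le\eps^{2K_1-k_3}
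\]
for an absolute constant $k_3$, which does not depend on $K_1$.

We fix $K_1=k_2+k_3+10$. Proposition \ref{nonlin} applies with $W_{\rm in}=0$. It gives a strong solution $U=U^a+W^b+W$ on $I$ with
\[
\|W(t_\eps)\|_{H^2}\le\eps^{2K_1-k_2-k_3}=\eps^{K_1+10}.
\]
On the other hand $\|v^b(t_\eps)\|_{L^2}\ge\eps^{K_1+3}$. The theorem follows with $K=K_1+4$. \qed

\subsection{Proof of Corollary \ref{iff}}
If (C) holds, we apply Lemma \ref{leading} and Theorems \ref{formal} and \ref{stab}.

Suppose that (T) fails at some point $(t,y)$. We choose $\theta_w\ne\theta^0$ at this point. Since $\rho_s\ne0$, we have $R\ne\rho^0$ there for $z=0$. The first equation in \eqref{order0}, which every WKB solution must satisfy, is violated. So there is no WKB solution, and a layer of velocity cannot be avoided.

Suppose finally that (T) holds and that $g(t_*,y_*)\ne0$ at some point of $[0,T)\times\Gamma$. We choose $\theta_w$ so that $g\,(\rho^0-R|_{z=0})>0$ at this point. Then $g\,\partial_zR>0$ for some $z$, whatever the layer profile. By Theorem \ref{instab} and the uniqueness of strong solutions, no WKB solution is stable. \qed

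\medskip
\noindent 2020 MSC: 76N20, 35Q35, 35B25, 76E17.

\end{document}
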